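\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\title[Sphere and Delaunay Theorems for Constant Scalar Curvature]
{Sphere and Delaunay Theorems for Complete Immersed Hypersurfaces with Constant Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

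\subjclass[2020]{53C42, 53C21, 35J60}
\keywords{Constant scalar curvature, immersed filling, Alexandrov reflection, Delaunay hypersurface, ends}

\begin{document}

\begin{abstract}
We develop a structure theory for noncompact immersed hypersurfaces of constant scalar curvature in Euclidean space. A properly immersed such hypersurface of $\R^{n+1}$, $n\ge3$, with finitely many asymptotic directions bounds an immersed flat manifold and stays within bounded distance of finitely many rays. With at most two directions, it is a round sphere or a Delaunay hypersurface. In $\R^4$, for positive scalar curvature, the hypothesis at infinity follows from finite topology. Thus one end is impossible, and two ends force a Delaunay hypersurface. Neither embeddedness nor a curvature bound is assumed. We also construct examples in $\R^4$ with any number $k\ge3$ of ends, so the rigidity stops exactly at two.
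\end{abstract}

\maketitle

\section{Introduction}

Let
$
F:M^n\looparrowright\R^{n+1},
$
$n\ge3$, be an immersion whose induced metric is complete. The manifold $M$ is smooth, connected and without boundary, but it may be noncompact. We write $\sigma_2$ for the second elementary symmetric function of the principal curvatures, so that
\[
\Scal_M=2\sigma_2 .
\]
Signs are specified in Section~\ref{sec:prelim}. Yau \cite[Problem~31]{Yau} asked whether a closed hypersurface of constant scalar curvature must be a sphere. This is now a theorem, and we study the complete form of the question.

\begin{problem}\label{prob}
Describe the complete immersed hypersurfaces of Euclidean space with constant positive scalar curvature.
\end{problem}

For closed hypersurfaces, Cheng and Yau \cite{CY} treated the convex case and Ros \cite{Ros88} the embedded case; see also Korevaar \cite{Kor}. Ros and Pinkall \cite{Ros87} observed that it is enough for the hypersurface to bound an immersed manifold. Li \cite{Li} obtained such fillings from the theorems of Huisken--Sinestrari \cite{HS} and Gromov \cite{Gr}, and settled Yau's problem in dimension three. Yau, You and Zhang \cite{YYZ} constructed the filling in every dimension and settled the closed problem completely.

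In the noncompact case, classification theorems have required a further pointwise condition: nonnegative sectional curvature \cite{CY}, local conformal flatness \cite{Cheng}, or constant mean curvature \cite{CW,FN}. The model for a global theory comes from surfaces of nonzero constant mean curvature that are properly \emph{embedded} in $\R^3$ and have finite topology. Meeks \cite{Meeks} proved that their ends are cylindrically bounded and that one end is impossible. Korevaar, Kusner and Solomon \cite{KKS} proved that two ends force a Delaunay surface, and Kapouleas \cite{Kap} constructed examples with more ends. We prove the counterparts of these three results for scalar curvature, for arbitrary proper \emph{immersions}.

We need three notions. The first is a noncompact version of the fillings in \cite{Ros87,Gr,Li,YYZ}.

\begin{definition}\label{def:filling}
Let $F$ have unit normal $\nu$, and let $U\subset\R^{n+1}$ be open. An immersed filling of $F$ over $U$ is an $(n+1)$-manifold with boundary $\Omega$, possibly empty or disconnected, together with a proper immersion $G:\Omega\to U$ and an identification $\partial\Omega=F^{-1}(U)$. We require that $G=F$ on $\partial\Omega$ and that $dG$ send the outward unit normal of the flat pullback metric to $\nu$. If $U=\R^{n+1}$, we speak simply of an immersed filling.
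\end{definition}

Next, for proper $F$, the set of \emph{asymptotic directions} $\partial_\infty M\subset S^n$ consists of all limits of $F(p_i)/|F(p_i)|$ along divergent sequences $p_i\in M$. Finally, a \emph{Delaunay hypersurface} is a hypersurface similar to a rotation hypersurface $\{(z,x')\in\R\times\R^n:|x'|=r(z)\}$ with
\begin{equation}\label{eq:delaunay}
\frac1{1+r_z^2}=r^2+\tau r^{2-n},\qquad \tau>0,
\end{equation}
and $\sigma_2=\binom n2$. These hypersurfaces are embedded and periodic. They form a one-parameter family running from the cylinder $S^{n-1}\times\R$ to a chain of spheres \cite{Leite}.

Our structure theorem holds in all dimensions and has no topological hypothesis.

\begin{theorem}\label{thm:structure}
Let $n\ge3$, and let $F:M^n\looparrowright\R^{n+1}$ be a proper immersion with constant scalar curvature. Suppose that $\partial_\infty M=\{v_1,\dots,v_k\}$ is finite, and let $\mathsf S$ be its linear span. Then:
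\begin{enumerate}
\item the scalar curvature is positive and $F$ admits an immersed filling;
\item outside a compact set, $F(M)$ lies within bounded distance of the rays $\R_+v_j$;
\item if $k\ge1$, the $v_j$ lie in no open hemisphere, and so $\dim\mathsf S\le k-1$;
\item $F(M)$ is invariant under the full orthogonal group $O(\mathsf S^\perp)$, acting about a suitable translate of $\mathsf S$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:two-directions}
Let $n\ge3$. A proper immersion $M^n\looparrowright\R^{n+1}$ with constant scalar curvature and at most two asymptotic directions is a diffeomorphism onto a round sphere or onto a Delaunay hypersurface. This applies in particular if the image lies in a solid cylinder $\R\times B^n$.
\end{corollary}

The case $k=0$ is the theorem of \cite{YYZ}. In dimension three, the hypothesis at infinity is a consequence of the topology. We say that $M$ has \emph{finite topology} if it is the interior of a compact manifold with boundary, and that an end is \emph{bounded} if one of its neighborhoods has bounded image.

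\begin{theorem}\label{thm:three}
Let $F:M^3\looparrowright\R^4$ be complete, of finite topology, and of constant positive scalar curvature. Suppose that no end is bounded, as is the case when $F$ is proper. Then $F$ is proper, each end lies within bounded distance of a ray, and Theorem~\ref{thm:structure} applies. In particular, $M$ cannot have exactly one end, and if $M$ has two ends, then $F$ is a diffeomorphism onto a Delaunay hypersurface.
\end{theorem}

Every larger number of ends does occur.

\begin{theorem}\label{thm:examples}
For every $k\ge3$ there is a proper immersion of $S^3$ minus $k$ points into $\R^4$ with constant scalar curvature $6$. It has $k$ distinct asymptotic directions, and each end converges exponentially to a Delaunay hypersurface.
\end{theorem}

\begin{corollary}\label{cor:punctures}
The three-sphere with $k\ge0$ punctures admits a proper immersion into $\R^4$ with constant positive scalar curvature if and only if $k\ne1$. All such immersions are rotation hypersurfaces if $k=0$ or $2$, and none is if $k\ge3$.
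\end{corollary}

Here is the outline of the proofs. The constructions in \cite{Gr,YYZ} sweep a closed hypersurface by parallel hyperplanes, starting from an empty section. A hypersurface with ends pointing in opposite directions offers no such starting position. We show that one may instead sweep by the level sets of a function whose Hessian has nonpositive trace on all $(n-1)$-planes. For $n\ge3$ this class contains the saddle $z^2-|x'|^2$, which is proper on a cylinder. Ros's integral argument needs compactness, so on the filling we use Alexandrov reflection, with the tilted planes of \cite{KKS} and the height estimate of Rosenberg \cite{Rosenberg}. In dimension three, Meeks's linking argument for annuli is replaced by an intrinsic one: the fill radius estimate of Gromov and Lawson \cite{GL} provides cross-sections of bounded diameter. The examples follow the gluing scheme of \cite{Kap,MP}; see \cite{MS} for an analogue in conformal geometry.

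Section~\ref{sec:prelim} contains the preliminaries, and Section~\ref{sec:filling} the filling theorem. In Section~\ref{sec:reflection} we prove Theorem~\ref{thm:structure} and Corollary~\ref{cor:two-directions}. Section~\ref{sec:three} treats dimension three. Section~\ref{sec:examples} constructs the examples and closes with the part of Problem~\ref{prob} that we leave open.

\section{Preliminaries and conventions}\label{sec:prelim}

We write $D$ for Euclidean derivatives. The shape operator is $A=D\nu$, so that a sphere has positive curvature for its outward normal. Put $H=\tr A$ and $P_1=H\Id-A$. The G\aa rding cone $\Gamma_2=\{H>0,\ \sigma_2>0\}$ is open and convex, and it is preserved by adding a positive semidefinite form. For a bilinear form $Q$, $\tr_VQ$ denotes its trace on a subspace $V$.

Let $Lu=\diver(P_1\nabla u)$ be the Cheng--Yau operator. If $\sigma_2$ is constant, its first variation under a deformation with normal speed $\phi$ is $-\mathcal L\phi$, where
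\begin{equation}\label{eq:jacobi}
\mathcal L\phi=L\phi+\tr(P_1A^2)\phi .
\end{equation}
For a unit vector $e$, the functions $h=\langle F,e\rangle$ and $\nu_e=\langle\nu,e\rangle$ then satisfy
\begin{equation}\label{eq:Lh}
Lh=-2\sigma_2\nu_e,\qquad L\nu_e=-\tr(P_1A^2)\nu_e ;
\end{equation}
see \cite{Rosenberg}. Whenever $\sigma_2$ is a positive constant, we rescale so that
\begin{equation}\label{eq:normalization}
\sigma_2=\binom n2 .
\end{equation}

\subsection{Positivity}
The first lemma is standard; compare \cite{CY,Li}.

\begin{lemma}\label{lem:positivity}
If \eqref{eq:normalization} holds, there is a global unit normal for which $A\in\Gamma_2$. For this normal, $P_1>0$; equivalently, $\tr_VA>0$ for every tangent $(n-1)$-plane $V$. Moreover, $\tr(P_1A^2)\ge2\sigma_2$.
\end{lemma}

\begin{proof}
Since $H^2=|A|^2+2\sigma_2>|A|^2$, the condition $H>0$ selects a global normal, and $H$ exceeds every principal curvature. Let $H_j=\sigma_j/\binom nj$, so that $H_2=1$. Newton's inequalities give $H_1\ge1$ and $H_3\le1/H_1\le H_1$. Hence
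\[
\tr(P_1A^2)=\sigma_1\sigma_2-3\sigma_3=\tbinom n2\bigl(nH_1-(n-2)H_3\bigr)\ge2\sigma_2. \qedhere
\]
\end{proof}

Suppose that $F$ is proper and $\partial_\infty M=\{v_1,\dots,v_k\}$. Write $x=z_jv_j+x_j'$ with $x_j'\perp v_j$. Outside a ball, $F(M)$ lies in the interiors of narrow disjoint cones about the $v_j$. Let $M_j$ be the part of $M$ over the $j$th cone on which $z_j\ge z_0$, for a large regular value $z_0$. Then $M\setminus\bigcup_j M_j$ is relatively compact, and
\begin{equation}\label{eq:branches}
\partial M_j\subset\{z_j=z_0\},\qquad z_j\text{ is proper on }M_j,\qquad |x_j'|=o(z_j)\text{ on }M_j .
\end{equation}

\begin{lemma}\label{lem:sign}
Under the hypotheses of Theorem~\ref{thm:structure}, $\sigma_2>0$.
\end{lemma}

\begin{proof}
If $M$ is compact, $A$ is definite at a point farthest from the origin. Otherwise consider $f=\frac14(z_1-T)^2-|x_1'|^2$ on $M_1$. Take for $T$ the value of $z_1$ at a distant point where $x_1'\ne0$. By \eqref{eq:branches}, $f$ is positive on $\partial M_1$ and tends to $+\infty$, so it has a negative interior minimum. There $Df\neq0$, and for $\nu=-Df/|Df|$ we have
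\[
|Df|\,A\ge-D^2f|_{TM}.
\]
The form on the right has eigenvalues $\lambda,2,\dots,2$ with $\lambda\ge-\frac12$. It lies in $\Gamma_2$ because $n\ge3$. Hence so does $A$.
\end{proof}

\subsection{Mirrors}
Assume \eqref{eq:normalization}. The equation is elliptic by Lemma~\ref{lem:positivity}, so $F$ is real analytic. Since $\Gamma_2$ is convex, the difference of two graphical solutions that are tangent at a point, with the same normal, satisfies a linear elliptic equation near that point. Thus the strong maximum principle and the Hopf boundary lemma apply, as in \cite{Kor}.

Let $R$ be the reflection in a hyperplane. We call the hyperplane a \emph{mirror} if there is an isometry $\iota$ between nonempty connected open subsets of $M$ with $F\circ\iota=R\circ F$. Since $M$ is complete and analytic, $\iota$ lifts and extends to an isometry of the universal cover \cite[Chapter~VI, Corollary~6.4]{KN}, and the identity persists by analyticity. Consequently:
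\begin{equation}\label{eq:continuation}
\parbox{0.82\textwidth}{for every path $\alpha$ starting at a point $p$ in the domain of $\iota$, there is a path $\alpha'$ starting at $\iota(p)$ with $F\circ\alpha'=R\circ F\circ\alpha$.}
\end{equation}
In particular, $F(M)$ is invariant under reflection in any mirror.

\section{Immersed fillings from saddle functions}\label{sec:filling}

In this section $M$ need not be connected or complete, and no equation is imposed.

\begin{theorem}\label{thm:filling}
Let $F:M^n\looparrowright\R^{n+1}$, $n\ge3$, be cooriented with $P_1>0$. Let $K$ be a closed set containing $F(M)$ in its interior, let $f\in C^\infty(\R^{n+1})$, and let $T\in(-\infty,\infty]$. Assume that:
\begin{enumerate}
\item[(a)] for every $t<T$, the sets $K\cap\{f\le t\}$ and $\{f\circ F\le t\}\subset M$ are compact;
\item[(b)] on $K$ we have $Df\ne0$ and $\tr_VD^2f\le0$ for every $(n-1)$-plane $V$;
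\item[(c)] every $x\in\partial K$ is a limit of points $y\notin K$ with $f(y)<f(x)$.
\end{enumerate}
Then $F$ has an immersed filling over $\{f<T\}$ with image in $K$.
\end{theorem}

For closed $M$ and linear $f$, this is the filling theorem of \cite{YYZ} in the strict case $P_1>0$. The device of attaching an outer side to obtain a covering, used in Step~1 below, also appears there. We apply it to all sheets at once, which removes the need for general position.

Call a smooth function $g$ \emph{admissible at $x$} if $g(x)=0$, $Dg(x)\ne0$, and $\tr_VD^2g(x)>0$ for every $(n-1)$-plane $V\perp Dg(x)$. Each sheet of $F$ through $x$ is the zero set of an admissible function with $Dg/|Dg|=\nu$. The first lemma shows that two outer sides always overlap in the region already swept.

\begin{lemma}\label{lem:overlap}
Let $f$ satisfy \textup{(b)} at $x$, and let $g_1,g_2$ be admissible at $x$, possibly equal. Then every neighborhood of $x$ meets $\{g_1>0,\ g_2>0,\ f<f(x)\}$.
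\end{lemma}

\begin{proof}
Take $x=0$. Put $g_3=f(0)-f$, $a_i=Dg_i(0)$, $Q_i=D^2g_i(0)$, and
\[
\Lambda=\Bigl\{\mu\in[0,\infty)^3:\sum\mu_ia_i=0\Bigr\}.
\]
We use the theorem of the alternative: the system $\langle a_i,w\rangle+b_i>0$, $i=1,2,3$, has a solution $w$ if and only if $\sum\mu_ib_i>0$ for all $\mu\in\Lambda\setminus\{0\}$. If $\Lambda=\{0\}$, take $b_i=0$. Then all $g_i$ are positive at $sw$ for small $s>0$.

Otherwise the $a_i$ are linearly dependent, so some $(n-1)$-plane $V$ is orthogonal to all of them. Since $a_3\ne0$, each $\mu\in\Lambda\setminus\{0\}$ has $\mu_1+\mu_2>0$. Therefore $Q_\mu=\sum\mu_iQ_i$ has positive trace on $V$. The cone $\Lambda$ has dimension at most two, so it is generated by two nonzero vectors $\mu',\mu''$, possibly equal. Choose an orthonormal basis of $V$ in which $Q_{\mu'}$ has constant diagonal; every symmetric form has one. Then $Q_{\mu'}$ is positive on all the basis vectors, and $Q_{\mu''}$ is positive on at least one of them, say $\xi$. Thus $Q_\mu(\xi,\xi)>0$ on $\Lambda\setminus\{0\}$. Solve the system with $b_i=\frac12Q_i(\xi,\xi)$. Then
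\[
g_i(s\xi+s^2w)=s^2\bigl(\langle a_i,w\rangle+b_i\bigr)+O(s^3)>0
\]
for small $s\neq0$.
\end{proof}

\begin{lemma}\label{lem:connected}
Let $f$ satisfy \textup{(b)} at $x$, and let $g$ be admissible at $x$. Then $x$ has arbitrarily small neighborhoods whose intersection with $O=\{g\ge0,\ f<f(x)\}$ is connected.
\end{lemma}

\begin{proof}
If $Dg(x)$ and $Df(x)$ are independent, use $g$ and $f$ as coordinates. Otherwise choose coordinates $(y_0,y)$ centered at $x$ with $y_0=f-f(x)$. Then $\{g=0\}$ is a graph $y_0=u(y)$ with $u(0)=0$ and $Du(0)=0$. We work in a box $|y_0|<\delta$ whose base is so small that $|u|<\delta/2$.

If the gradients point in opposite directions, then $O=\{y_0\le u(y),\ y_0<0\}$. Every point is joined vertically to the level $y_0=-3\delta/4$, so $O$ is connected.

If they point in the same direction, then $O=\{u(y)\le y_0<0\}$, and it suffices to connect $\{u<0\}$. The Hessian of $u$ at $0$ is the form $D^2f-\frac{|Df|}{|Dg|}D^2g$ on the tangent space of $\{g=0\}$. Its trace on every $(n-1)$-plane is negative, so it has at least two negative eigenvalues. We may therefore write $y=(y',y'')$ with $y'\in\R^2$, and choose a base $\{|y'|\le r',\ |y''|\le r''\}$ on which $u$ is concave in $y'$ and is negative where $|y'|=r'$. Along a line in the $y'$-variables, a concave function is nonincreasing in at least one direction from any given point. Hence every point of $\{u<0\}$ is joined within $\{u<0\}$ to the connected set $\{|y'|=r'\}$.
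\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:filling}}]
Put $U_t=\{f<t\}$. For very negative $t$, the empty manifold is a filling over $U_t$. An increasing union of fillings over sets $U_t$ is again a filling. By Zorn's lemma, it suffices to extend a given filling $(\Omega,G)$ over $U_t$, $t<T$, with image in $K$, to such a filling over some $U_{t+\eps}$.

Let $x\in K\cap\{f=t\}$. By (a) and (b), there is a small coordinate ball $B$ about $x$ with the following properties. The set $B^-=B\cap U_t$ is a half-ball, and $F^{-1}(B)$ consists of finitely many sheets $\{g_i=0\}$, $1\le i\le m$, with $g_i$ admissible at $x$. Call a filling over $B$ \emph{standard} if it is the disjoint union of the sets $B\cap\{g_i\le0\}$ and finitely many copies of $B$. By properness, any filling defined near $x$ becomes standard when $B$ is small enough.

\smallskip\noindent\emph{Step 1: local extension.}
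For each $i$, attach $O_i=B^-\cap\{g_i\ge0\}$ to $G^{-1}(B^-)$ along the $i$th boundary sheet. The result is a manifold without boundary, with a proper local diffeomorphism to $B^-$. It is therefore a finite disjoint union of copies of $B^-$.

By Lemmas~\ref{lem:overlap} and~\ref{lem:connected}, there is a smaller ball $B'$ such that each $O_i\cap B'$ is nonempty and lies in one component of $O_i$. Hence it lies in a single copy of $B^-$. For $i\ne j$, the images of $O_i\cap B'$ and $O_j\cap B'$ have a common interior point by Lemma~\ref{lem:overlap}. Each copy maps injectively, so these two pieces lie in different copies. Removing the attached pieces, we see that over $B'\cap U_t$ the filling $\Omega$ is the restriction of a standard filling $\Omega_x$ over $B'$.

If $x$ is interior to $K$, we take $B\subset K$. If $x\in\partial K$, then $m=0$, and $B^-\not\subset K$ by (c). The covering then has an empty fiber, so $\Omega_x$ is empty. In both cases $\Omega_x$ has image in $K$.

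\smallskip\noindent\emph{Step 2: local uniqueness.}
Suppose that two fillings are defined near $x$, with a given isomorphism between their restrictions over $U_t$. Isomorphisms are understood to commute with the immersions and to be the identity on $M$. Over a small $B$ both fillings are standard, and attaching the sets $B\cap\{g_i\ge0\}$ turns both into trivial coverings of $B$. The given isomorphism, together with the identity on each $O_i$, identifies these coverings over $B^-$. This identification extends uniquely over $B$. It matches the two copies containing the $i$th attached piece, since $O_i\ne\emptyset$. Thus the given isomorphism extends uniquely to an isomorphism of the fillings near $x$.

\smallskip\noindent\emph{Step 3: patching.}
Cover the compact set $K\cap\{f=t\}$ by finitely many balls, each relatively compact in one of the balls $B'$. By Step~2, the corresponding local extensions are uniquely isomorphic near the points of $K\cap\{f=t\}$ in the closures of the overlaps. Uniqueness gives the cocycle condition near the closures of triple overlaps. By compactness, for small $\eps$ these neighborhoods contain all points of the overlaps that lie in $K\cap\{t\le f\le t+\eps\}$. Outside $K$ all the fillings are empty. They therefore patch with $\Omega$ to a filling over $U_{t+\eps}$ with image in $K$.
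\end{proof}

\section{Reflection on an immersed filling}\label{sec:reflection}

From now on $M$ is complete and connected, and \eqref{eq:normalization} holds. Let $(\Omega,G)$ be a filling over $U$ of $F$, or of its restriction to an open subset of $M$.

A segment in $U$ has at most one lift to $\Omega$ with a given initial point. By properness, a lift can be continued until it reaches $\partial\Omega$. If a sequence of segments converges to a segment in $U$, then any lifts of them subconverge to a lift of the limit.

Fix a unit vector $e$, regarded as pointing upward, and a height function $h=\langle x,e\rangle+\text{const}$. An \emph{$e$-chord} is a lift of a nondegenerate segment parallel to $e$ with both endpoints on $\partial\Omega$. We also count a point of $\partial\Omega$ with $\nu_e=0$ as a \emph{trivial} $e$-chord. With this convention, limits of chords are chords, even when $e$ varies. A chord with top $p^+$ and bottom $p^-$ has \emph{level} $\frac12(h(p^+)+h(p^-))$. A nontrivial chord is \emph{clean} if only its endpoints lie on $\partial\Omega$. Let $R_t$ be the reflection in $\{h=t\}$.

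The next lemma is Alexandrov's touching argument. The level plays the role of the Alexandrov function of \cite{KKS}.

\begin{lemma}\label{lem:mirror}
Let an $e$-chord have top $p^+$, bottom $p^-$ and level $t$. Suppose that every interior point $y$ near $p^+$ with $h(y)>t$ satisfies the following conditions:
\begin{enumerate}
\item the segment from $G(y)$ to $R_tG(y)$ lies in $U$;
\item the upward lift from $y$ reaches $\partial\Omega$;
\item no clean $e$-chord through $y$ has level greater than $t$.
\end{enumerate}
Then $\{h=t\}$ is a mirror, with $\iota(p^+)=p^-$.
\end{lemma}

\begin{proof}
The segment in (1) lifts from $y$. Otherwise the lift would meet $\partial\Omega$ above the height $2t-h(y)$, and (2) would give a clean chord violating (3). As $y\to p^+$, these lifts converge to the given chord, so their endpoints converge to $p^-$. Thus $R_t$ maps the image of the part of $\Omega$ near $p^+$ with $h>t$ into the image of a small neighborhood of $p^-$.

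If the chord is nontrivial, the reflected sheet at $p^+$ touches the sheet at $p^-$ from the inside, with the same outward normal. The strong maximum principle shows that the two sheets coincide.

If it is trivial, write $\Omega$ near $p^+$ as the subgraph of a function $u(s,\xi)$ over the tangent plane, with $s=h-t$. Then $u(-s,\xi)-u(s,\xi)$ is nonnegative for $s\ge0$, vanishes for $s=0$, and has zero gradient at the origin. By the Hopf lemma it vanishes identically.
\end{proof}

\subsection{A convex hull estimate}
For embedded hypersurfaces, the following estimate is due to Rosenberg \cite{Rosenberg}. The last paragraph of the proof is his argument.

\begin{proposition}\label{prop:hull}
Let $M$ be noncompact, and let $N\subset M$ be a compact smooth domain. Then $F(N)$ lies within distance $2$ of the convex hull of $F(\partial N)$.
\end{proposition}

\begin{proof}
It suffices to prove that $h\le2$ on $N$ whenever a height function $h$ is negative on $\partial N$. Suppose that $2b=\max_Nh>0$. Apply Theorem~\ref{thm:filling} to the interior of $N$, with $f=-h$, $T=0$, and $K$ a large ball. We obtain a filling $\Omega$ over $\{h>0\}$. Its height is at most $2b$, and all upward lifts reach its boundary.

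We claim that no chord has level greater than $b$. Chords of level at least $t>b$ lie in the compact set $\{h\ge2t-2b\}$. So if the claim fails, some chord has maximal level $t>b$, and Lemma~\ref{lem:mirror} shows that $\{h=t\}$ is a mirror. Each component of $N$ has nonempty boundary. Hence there is a path in $N\cap\{h\ge0\}$ from $p^+$ to a point with $h=0$. The reflected path given by \eqref{eq:continuation} starts at $p^-\in N$ and has height at least $2t-2b>0$. It cannot meet $\partial N$, so it stays in $N$. But it ends at height $2t>2b$, a contradiction.

It follows that $\nu_e>0$ on $N\cap\{h>b\}$. Indeed, a point there with $\nu_e=0$ is a trivial chord, and a point with $\nu_e<0$ is the bottom of a chord. In either case the level would exceed $b$.

By \eqref{eq:Lh} and Lemma~\ref{lem:positivity}, $L(h-\nu_e)\ge0$ on $N\cap\{h>b\}$, and $h-\nu_e\le b$ on the boundary of this set. The maximum principle gives $2b-1\le b$, that is, $2b\le2$.
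\end{proof}

\subsection{The structure theorem}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:structure}}]
By Lemma~\ref{lem:sign}, we may assume \eqref{eq:normalization}.

\smallskip\noindent\emph{Step 1: assertions \textup{(2)} and \textup{(3)}.}
Let $T$ be a large regular value of $z_j$ on $M_j$. By \eqref{eq:branches}, the boundary of $M_j\cap\{z_j\le T\}$ is mapped into the convex set $\{|x_j'|\le C_0+\eps_Tz_j\}$, where $C_0$ is fixed and $\eps_T\to0$ as $T\to\infty$. Proposition~\ref{prop:hull} gives
\[
|x_j'|\le C_0+2+\eps_T(z_j+2)\qquad\text{on }M_j\cap\{z_j\le T\}.
\]
Letting $T\to\infty$ proves (2).

If $k\ge1$ and $\langle v_j,e\rangle<0$ for all $j$, then $h=\langle F,e\rangle$ tends to $-\infty$ at infinity. Proposition~\ref{prop:hull}, applied to $\{h\ge-T\}$, gives $\max h\le2-T$ for arbitrarily large $T$. This is impossible. Linearly independent vectors lie in an open hemisphere, so (3) follows.

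\smallskip\noindent\emph{Step 2: the filling.}
Let $Z_j=\{z_j\ge0,\ |x_j'|\le r_0\}$, and let $\mathsf B$ be the closed ball of radius $r_1>r_0$ about the origin. Choose $r_0$ and then $r_1$ so large that $F(M)$ lies in the interior of
\[
K=\mathsf B\cup Z_1\cup\dots\cup Z_k
\]
and the closures of the sets $Z_j\setminus\mathsf B$ are disjoint. Take a smooth function $\psi$ equal to $z_j^2-|x_j'|^2$ near each of these closures. There
\[
\tr_VD^2\psi\le2-2(n-2)\le0
\]
for every $(n-1)$-plane $V$. For large $C$, the function $f_0=\psi-C\sqrt{1+|x|^2}$ is concave on $\mathsf B$, so it satisfies the trace inequality on all of $K$. The set $Df_0(K)$ lies within bounded distance of finitely many rays, so it misses some vector $a$.

The function $f=f_0-\langle a,x\rangle$ satisfies (b) of Theorem~\ref{thm:filling}. It tends to $+\infty$ on $K$, which gives (a) with $T=\infty$. Near a point of $\partial K$, the complement of $K$ is $\{g_1>0,\ g_2>0\}$, where $g_1$ and $g_2$ are among the functions $|x|^2-r_1^2$ and $|x_j'|^2-r_0^2$. These are admissible because $n\ge3$, so Lemma~\ref{lem:overlap} gives (c). We obtain an immersed filling with $G(\Omega)\subset K$. This proves (1).

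\smallskip\noindent\emph{Step 3: every unit vector $e\perp\mathsf S$ is normal to a mirror.}
Suppose not. For $e'$ near $e$ we use the height function $h'=\langle x,e'\rangle$. Segments in $K$ with direction near $e$ have uniformly bounded length. Hence every interior point of $\Omega$ lies on a unique clean $e'$-chord, and conditions (1) and (2) of Lemma~\ref{lem:mirror} always hold.

The function $h=\langle x,e\rangle$ is bounded on $K$, so the supremum $m$ of the levels of clean $e$-chords is finite. By Lemma~\ref{lem:mirror}, every $e$-chord has level strictly less than $m$. By compactness there is $\eta>0$ such that, for all $e'$ close or equal to $e$,
\begin{equation}\label{eq:core-chords}
\text{every $e'$-chord meeting $G^{-1}(\mathsf B)$ has level less than $m-\eta$.}
\end{equation}
Choose a clean $e$-chord of level greater than $m-\eta$, with bottom $p^-$. By \eqref{eq:core-chords} it lies over $Z_j\setminus\mathsf B$ for some $j$. (If $k=0$, this is already a contradiction.) Fix an interior point $y$ on it with $h(y)+h(p^-)>2(m-\eta)$, and put
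\[
e'=(\cos\eps)\,e-(\sin\eps)\,v_j,\qquad \eps>0\text{ small}.
\]

We first find a high $e'$-chord. Choose $y'$ tending to $y$ as $\eps\to0$, with $G(y')$ on the line through $F(p^-)$ in the direction $e'$. For small $\eps$, the downward lift from $y'$ meets $\partial\Omega$ no later than when it is over $F(p^-)$. Otherwise, along a sequence $\eps\to0$, we would have interior lifts converging to the lift from $y$ to $p^-$. Their endpoints would lie over $F(p^-)$ and converge to $p^-$, so they would equal the boundary point $p^-$. Thus the clean $e'$-chord through $y'$ has level at least $\frac12(h'(y')+h'(p^-))>m-\eta$. By \eqref{eq:core-chords}, it lies over $Z_j$.

On $Z_j$ we have $h'\le r_0-z_j\sin\eps$. Therefore the $e'$-chords over $Z_j$ with level at least $m-\eta$ form a nonempty compact family. Take one of maximal level $t$. It avoids $G^{-1}(\mathsf B)$. A clean $e'$-chord through a point near its top either meets $G^{-1}(\mathsf B)$ or lies over $Z_j$, and in both cases its level is at most $t$. By Lemma~\ref{lem:mirror}, there is a mirror normal to $e'$.

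The reflection in this mirror preserves $F(M)$, so its linear part permutes the finite set $\partial_\infty M$. But it moves $v_j$ by the distance $2\sin\eps$. For small $\eps$ this is a contradiction.

\smallskip\noindent\emph{Step 4: the symmetry.}
The projection of $F(M)$ to $\mathsf S^\perp$ is bounded, and it is preserved by all the reflections found in Step~3. They therefore fix the center of its smallest enclosing ball. Reflections generate the orthogonal group, and (4) follows.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:two-directions}}]
Theorem~\ref{thm:structure} excludes $k=1$. If $k=0$, then $F(M)$ is connected, has measure zero, and is invariant under $O(n+1)$. So it is a round sphere.

If $k=2$, then $F(M)$ is invariant under the rotations about a line. The rotation fields are tangent to $F$, since otherwise $F(M)$ would have interior points. Thus, away from the axis, $F$ is locally a rotation hypersurface. Let $r$ be the distance to the axis and $c$ the radial component of $\nu$. The principal curvatures are $c/r$, with multiplicity $n-1$, and the curvature $\mu$ of the meridian. Since $P_1>0$, we have $c>0$, so the meridian is a graph $r(z)$. Integrating \eqref{eq:normalization} along it gives
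\[
c^2=r^2+\tau r^{2-n},\qquad c\mu=r-\tfrac{n-2}2\tau r^{1-n}
\]
for a constant $\tau$.

If $\tau=0$, then $F(M)$ is a sphere by analyticity, contrary to $k=2$. If $\tau<0$, then $r$ is bounded away from zero and $\mu>0$. The meridian is a complete geodesic, so it would be the graph of a positive strictly concave function with infinite length in both directions. This is impossible. Hence $\tau>0$, and by analyticity $F$ maps into a Delaunay hypersurface.

In both cases $F$ is a local isometry from a complete connected manifold to a simply connected one. It is therefore a diffeomorphism.
\end{proof}

\section{Finite topology and the three-dimensional case}\label{sec:three}

We use the following form of the fill radius estimate.

\begin{theorem}[Gromov--Lawson {\cite[Theorem~10.7]{GL}}]\label{thm:GL}
There is a universal constant $\rho$ with the following property. In a complete orientable Riemannian three-manifold with $\Scal\ge1$, every null-homologous closed curve is null-homologous in its $\rho$-neighborhood.
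\end{theorem}

The passage from this estimate to cross-sections of bounded diameter also goes back to \cite[\S10]{GL}. We give the version needed here.

\begin{lemma}\label{lem:cuts}
Let $M^3$ be complete, orientable and of finite topology, with $\Scal\ge1$. Let $E\cong\Sigma\times[0,\infty)$, with $\Sigma$ connected, be a neighborhood of an end. Then $E$ is exhausted by compact domains $E_i$ with $\partial E_i=\partial E\sqcup\Sigma_i$, where $\Sigma_i$ has diameter at most $6\rho+8$ in $M$.
\end{lemma}

\begin{proof}
Fix $o\in M$ and put $d=\operatorname{dist}(o,\cdot)$. Choose $r_0$ so that every class in $H_1(M;\mathbb Z)$ is represented by a loop at $o$ in $\{d\le r_0\}$. Let $r>r_0+2\rho+3$. We claim that two points $p,q$ joined by a path $\sigma$ in $\{|d-r|\le1\}$ are at distance at most $6\rho+8$.

Let $\gamma_p,\gamma_q$ be minimizing geodesics from $o$ to $p,q$. Add a loop in $\{d\le r_0\}$ to the triangle formed by $\gamma_p$, $\sigma$ and $\gamma_q$, so as to obtain a null-homologous closed curve $\gamma$. By Theorem~\ref{thm:GL}, $\gamma$ bounds in its closed $\rho$-neighborhood $\mathcal U$. Put $r'=r-\rho-3$. The set $\mathcal U\cap\{r'\le d\le r'+1\}$ is the union of the closed sets $S_p$ and $S_q$ of its points within $\rho$ of $\gamma_p$ and of $\gamma_q$, respectively.

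If $S_p\cap S_q=\emptyset$, define a map $\mathcal U\to\R/\mathbb Z$ to be $d-r'$ on $S_p$ and zero elsewhere. It is continuous and has degree $\pm1$ on $\gamma$, which is impossible. So there is a point in $S_p\cap S_q$. Its distance to each of $p$ and $q$ is at most $\rho+(r+1)-(r'-\rho)=3\rho+4$. This proves the claim.

Choose a smooth function $\tilde d$ with $|\tilde d-d|<1$, and regular values $r_i\to\infty$. For large $i$, the closed surface $E\cap\{\tilde d=r_i\}$ has odd intersection number with a ray $\{\mathrm{pt}\}\times[0,\infty)$. The same then holds for one of its components $\Sigma_i$. Since $H_2(E;\mathbb Z_2)=\mathbb Z_2$, the surface $\Sigma_i$ and $\partial E$ together bound a compact domain $E_i$. These domains exhaust $E$ because the $\Sigma_i$ leave every compact set. The diameter bound follows from the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:three}}]
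Normalize $\Scal_M=6$. By Lemma~\ref{lem:positivity}, $M$ is orientable. Fix an end $E$, take $E_i$ and $\Sigma_i$ from Lemma~\ref{lem:cuts}, and choose $x_i\in F(\Sigma_i)$. By Proposition~\ref{prop:hull}, there is a constant $C$, independent of $i$, such that $F(E_i)$ lies within distance $C$ of the segment $[0,x_i]$.

The end is not bounded, so $|x_i|\to\infty$. Pass to a subsequence for which $x_i/|x_i|\to v$ and $E_i$ lies in the interior of $E_{i+1}$ relative to $E$. Letting $i\to\infty$ shows that $F(E)$ lies within distance $C$ of the ray $\R_+v$. Applying Proposition~\ref{prop:hull} to the domain between $\Sigma_i$ and $\Sigma_{i+1}$, we get on that domain
\[
\langle F,v\rangle\ge\min\{\langle x_i,v\rangle,\langle x_{i+1},v\rangle\}-C',
\]
with $C'$ independent of $i$. The right side tends to infinity. Hence $F|_E$ is proper and has the single asymptotic direction $v$.

Thus $F$ is proper, and it has at most as many asymptotic directions as ends. Theorem~\ref{thm:structure} and Corollary~\ref{cor:two-directions} complete the proof.
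\end{proof}

\begin{remark}
The hyperplane shows that Theorem~\ref{thm:three} requires positive scalar curvature. The theorem is special to dimension three: for $n\ge4$, the product $S^{n-2}\times\R^2$ has constant positive scalar curvature, finite topology and one end. Corollary~\ref{cor:two-directions} fails for $n=2$, because the cylinder over any closed plane curve is flat.
\end{remark}

\section{Examples with three or more ends}\label{sec:examples}

We attach $k$ half-Delaunay hypersurfaces with small necks to the unit sphere $S^3\subset\R^2\times\R^2$. Let $v_1,\dots,v_k$ be the vertices of a regular polygon in the unit circle of the first factor. All functions and maps will be invariant or equivariant under $D_k\times O(2)$, where $D_k$ is the dihedral group. This group fixes no nonzero vector, and the stabilizer of $v_j$ contains $-\Id$ on $v_j^\perp$. Constants are independent of the small parameter $\tau>0$.

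\subsection{The Jacobi operator of a Delaunay hypersurface}
Fix $v=v_j$. We parametrize \eqref{eq:delaunay}, with $n=3$, by
\[
Y_\tau(s,\theta)=z(s)v+r(s)\theta,\qquad \nu=b(s)v+c(s)\theta,\qquad \theta\in S^2\subset v^\perp,
\]
so that the metric is $r^2(ds^2+g_{S^2})$. We take $z(0)=0$ and $r(0)=\max r$. Put
\[
a=\frac\tau r,\qquad q=\frac{r^2-a/2}{r^2+a}\in\bigl[-\tfrac12,1\bigr].
\]
Then $b^2+c^2=1$, $c^2=r^2+a$, and
\begin{equation}\label{eq:ode}
z'=rc,\quad r'=-rb,\quad b'=qc^2,\quad c'=-qbc,\quad q'=-(1-q)(1+2q)b .
\end{equation}
The principal curvatures are $\frac cr(q,1,1)$. All derivatives of $\log r$, $\log c$, $b$ and $q$ are uniformly bounded, and for $s\ge0$,
\begin{equation}\label{eq:sizes}
\max\{a,\tau^{2/3}\}\le c^2\le1,\qquad |a'|\le a,\qquad a\le2\tau e^{s}.
\end{equation}
On compact $s$-intervals, $Y_\tau$ depends smoothly on $\tau$ up to $\tau=0$. The limit $Y_0$ parametrizes $S^3\setminus\{\pm v\}$, with $r_0=c_0=\operatorname{sech}s$ and $b_0=\tanh s$.

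Since $P_1=\frac cr\operatorname{diag}(2,1+q,1+q)$, the operator \eqref{eq:jacobi} is
\begin{equation}\label{eq:Ldel}
\mathcal L\phi=\frac2{r^3}\Bigl[(c\phi')'+\frac{c(1+q)}2\Delta_{S^2}\phi+c^3(q^2+q+1)\phi\Bigr].
\end{equation}
From \eqref{eq:ode} we get $(cc')'=c^2\bigl((1+q)b^2-q^2c^2\bigr)$. Hence
\begin{equation}\label{eq:J}
\mathcal L(cw)=\frac{2c^2}{r^3}J_\tau w,\qquad
J_\tau w=w''-3qb\,w'+\frac{1+q}2(\Delta_{S^2}+2)w .
\end{equation}
The operator $J_\tau$ is uniformly elliptic with uniformly bounded coefficients, however small the necks are.

Let $M=S^3\setminus\{v_1,\dots,v_k\}$. Use the coordinates $(s,\theta)$ of $Y_0$ on disjoint punctured caps $\{s\ge s_0\}$ about the $v_j$, with $s_0>0$. Invariant functions are even in $\theta$. Call $M_c=M\setminus\{s>s_0+2\}$ the \emph{core}. Write $\bar f(s)$ for the mean of $f$ over $S^2$, and $|f|_{l,s}$ for its $C^{l,1/2}$ norm on $[s,s+1]\times S^2$. Set $\delta=9/20$, and let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of invariant functions with norms
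\begin{align*}
\|w\|_{\mathcal X}&=\|w\|_{C^{2,1/2}(M_c)}+\sup_{s\ge s_0}e^{\delta s}|w|_{2,s},\\
\|f\|_{\mathcal Y}&=\|f\|_{C^{0,1/2}(M_c)}+\sup_{s\ge s_0}e^{\delta s}|f|_{0,s}
+\tau^{1/20}\sup_{s\ge s_0+2}a^{-1}e^{2\delta s}|\bar f(s)| .
\end{align*}

\begin{lemma}\label{lem:end}
For small $\tau$ and $f\in\mathcal Y$, the equation $J_\tau w=f$ has an invariant solution on $\{s\ge s_0+1\}$, linear in $f$, with $e^{\delta s}|w|_{2,s}\le C\|f\|_{\mathcal Y}$.
\end{lemma}

\begin{proof}
Assume $\|f\|_{\mathcal Y}=1$. We solve separately for $f-\bar f$ and for $\bar f$.

The function $f-\bar f$ involves only spherical harmonics of degree at least two, on which $-(\Delta_{S^2}+2)\ge4$. Solve on finite cylinders with zero boundary values; this is possible since the zeroth-order coefficient of each mode is negative. Where it is positive, $u(s)=\|w(s,\cdot)\|_{L^2(S^2)}$ satisfies
\[
u''-3qb\,u'-2(1+q)u\ge-Ce^{-\delta s}.
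\]
For $q\in[-\frac12,1]$ we have $\delta^2+3|q|\delta-2(1+q)\le-\frac1{10}$. The maximum principle therefore gives $u\le Ce^{-\delta s}$. Schauder estimates give the bound in $C^{2,1/2}$. Letting the length of the cylinder tend to infinity, we obtain a solution with this bound. It is unique by the same maximum principle, and hence linear in $f$.

For the mean, put $\phi=c\bar w$. By \eqref{eq:Ldel} and \eqref{eq:J}, we must solve
\begin{equation}\label{eq:radial}
(c\phi')'+c^3(q^2+q+1)\phi=c^2\bar f .
\end{equation}
The function $b$ solves the homogeneous equation. To find a second solution, note that $r^2a^2=\tau^2$. So where $b^2\le\frac12$, one of $r^2$ and $a$ is at least $\frac14$ and the other is $O(\tau)$. Hence $|q|\ge\frac14$ there for small $\tau$. Let $\chi_0$ be a cutoff equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$. Define $\beta$ and $I$ by
\[
\beta=-\frac{\chi_0(b^2)}q,\qquad I'=\frac{1+c^3q\beta-cb\beta'}{cb^2}.
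\]
By \eqref{eq:ode}, both $1+c^3q\beta=1-c^3\chi_0(b^2)$ and $b\beta'$ are $O(b^2)$. Thus $|\beta|\le C$ and $|I'|\le C/c$. The function $\phi_2=\beta+bI$ satisfies $c(b\phi_2'-b'\phi_2)=1$, so it is a second homogeneous solution. We solve \eqref{eq:radial} by
\[
\phi(s)=\int_s^\infty\bigl(b(s)\phi_2(t)-b(t)\phi_2(s)\bigr)\,c(t)^2\bar f(t)\,dt .
\]
Put $d=t-s$ and $c_*=\min_{[s,t]}c$. The kernel in parentheses is at most $C(1+d)/c_*$ in absolute value.

By \eqref{eq:sizes}, the quantity $a(t)/(c(s)c_*)$ is bounded by each of $e^d$, $\tau^{-2/3}$ and $2\tau^{1/3}e^t$. The geometric mean of these bounds, with weights $\frac8{20},\frac3{20},\frac9{20}$, gives
\[
\frac{a(t)}{c(s)c_*}\le2\tau^{1/20}e^{2d/5}e^{\delta t}.
\]
For $t\ge s_0+2$ we have $|\bar f(t)|\le\tau^{-1/20}a(t)e^{-2\delta t}$. The range $t\le s_0+2$ contributes a bounded amount, and only when $s\le s_0+2$. Hence
\[
|\bar w(s)|\le Ce^{-\delta s}\Bigl(1+\int_0^\infty(1+d)e^{-d/20}\,\mathrm dd\Bigr)\le Ce^{-\delta s}.
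\]
The equation then bounds the derivatives of $\bar w$.
\end{proof}

\subsection{The gluing}
Let $\chi(s)$ be a cutoff that vanishes for $s\le s_0$ and off the caps, and equals $1$ for $s\ge s_0+1$. Extend $c_0$ from the caps to a smooth positive invariant function $\omega$ on $M$. By \eqref{eq:J}, $J_0$ extends to $M$ as $J_0w=\omega(\Delta_{S^3}+3)(\omega w)$. Put
\[
J=(1-\chi)J_0+\chi J_\tau,\qquad f_1=\omega(\Delta_{S^3}+3)(\chi b_0).
\]
The function $f_1$ is supported in $\{s_0\le s\le s_0+1\}$. It records the effect of translating the ends along their axes.

\begin{lemma}\label{lem:inverse}
For small $\tau$, the operator $\mathcal T(w,\zeta)=Jw+\zeta f_1$ has a right inverse $\mathcal S:\mathcal Y\to\mathcal X\times\R$ whose norm is bounded independently of $\tau$.
\end{lemma}

\begin{proof}
Cut off the solution of Lemma~\ref{lem:end} in $\{s_0+1\le s\le s_0+2\}$. This reduces the problem, by a uniformly bounded linear operation, to data $f$ supported in the core.

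The kernel of $\Delta_{S^3}+3$ consists of the linear functions, and none of them is invariant except zero. So $\omega(\Delta_{S^3}+3)\phi=f$ has a unique invariant solution on $S^3$. On each cap $\{s>s_0+2\}$, $\phi$ solves the homogeneous equation and is smooth across the pole. Its mean is therefore $\zeta b_0$ for a constant $\zeta$. By evenness, $\phi-\zeta b_0=O(e^{-2s})$, together with its derivatives in $(s,\theta)$. Thus $w=(\phi-\zeta\chi b_0)/\omega$ satisfies
\[
J_0w+\zeta f_1=f,\qquad |\zeta|+\|w\|_{C^{2,1/2}(M_c)}+\sup_{s\ge s_0}e^{s}|w|_{2,s}\le C\|f\|_{\mathcal Y},
\]
and $\bar w=0$ for $s\ge s_0+2$.

The mean of $(J-J_0)w$ also vanishes for $s\ge s_0+2$. The coefficients of $J-J_0$ are uniformly bounded and tend to zero smoothly on compact sets. Since $\delta<1$, it follows that $\|(J-J_0)w\|_{\mathcal Y}\le o(1)\|f\|_{\mathcal Y}$ as $\tau\to0$. We have constructed a uniformly bounded approximate right inverse whose error has norm $o(1)$. A Neumann series makes it exact.
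\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:examples}}]
For $(w,\zeta)\in\mathcal X\times\R$, define $F_{w,\zeta}:M\to\R^4$ by
\[
F_{w,\zeta}=(1-\chi)(1+\tau\omega w)Y_0+\chi\,(Y_\tau+\tau\zeta v+\tau cw\,\nu),
\]
where $Y_0$ denotes the inclusion of $M$ in $S^3$. We must find a zero of
\[
\mathcal N(w,\zeta)=\frac1\tau\Bigl((1-\chi)\frac\omega2+\chi\frac{r^3}{2c^2}\Bigr)\bigl(3-\sigma_2(F_{w,\zeta})\bigr).
\]
Put $f_0=\omega(\Delta_{S^3}+3)\bigl(\chi\langle\partial_\tau Y_\tau|_{\tau=0},Y_0\rangle\bigr)$. Every $Y_\tau$ has $\sigma_2=3$, so $f_0$ is supported in $\{s_0\le s\le s_0+1\}$. Write
\[
\mathcal N=\mathcal T+f_0+\mathcal E .
\]
Fix $\Lambda$, independent of $\tau$, with $\Lambda\ge1+\|\mathcal S\|\,\|f_0\|_{\mathcal Y}$. We estimate $\mathcal E$ on the ball of radius $\Lambda$ in $\mathcal X\times\R$.

On the core, Taylor's formula in $\tau$ shows that $\mathcal E$ and its derivative with respect to $(w,\zeta)$ are $O(\tau)$ in $C^{0,1/2}$.

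For $s\ge s_0+1$, the map $F_{w,\zeta}$ is a translate of the normal graph of $\tau cw$ over $Y_\tau$. Dilate the band $[s,s+1]\times S^2$ by the factor $1/r(s)$. By \eqref{eq:ode}, the dilated band has uniformly bounded geometry, and the graph function has $C^{2,1/2}$ norm at most $Cac|w|_{2,s}$. By \eqref{eq:sizes},
\begin{equation}\label{eq:small}
ae^{-\delta s}\le a^\delta e^{-\delta s}\le(2\tau)^\delta,
\end{equation}
so this norm is uniformly small. In particular, $F_{w,\zeta}$ is an immersion. In the dilated picture, the Taylor remainder of $\sigma_2$ after its linear term is $O(a^2c^2|w|_{2,s}^2)$. Undoing the dilation multiplies it by $r^{-2}$, and $\mathcal N$ contains the further factor $r^3/(2\tau c^2)$. By \eqref{eq:J}, the linear term becomes $J_\tau w$, and
\[
|\mathcal E(w,\zeta)|_{0,s}\le Ca\,|w|_{2,s}^2\le C\Lambda^2ae^{-2\delta s}.
\]
In the same way, the derivative of $\mathcal E$ in a direction $\dot w$ is bounded by $Ca|w|_{2,s}|\dot w|_{2,s}$.

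Together with \eqref{eq:small}, these estimates show that $\mathcal E$ and its derivative are $O(\tau^{1/20})$ as maps into $\mathcal Y$. For small $\tau$, the map
\[
(w,\zeta)\longmapsto-\mathcal S\bigl(f_0+\mathcal E(w,\zeta)\bigr)
\]
is therefore a contraction of the ball. Its fixed point is a zero of $\mathcal N$.

The resulting immersion has $\sigma_2=3$, and it is smooth by elliptic regularity. On the $j$th cap it is a normal graph of size $O(e^{-\delta s})$ over a translate of the periodic hypersurface $Y_\tau$. Hence it is proper, its asymptotic directions are $v_1,\dots,v_k$, and its ends converge exponentially to Delaunay hypersurfaces.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:punctures}}]
Spheres, Delaunay hypersurfaces and Theorem~\ref{thm:examples} give existence for $k\ne1$. Theorem~\ref{thm:three} and Corollary~\ref{cor:two-directions} exclude $k=1$ and give the classification for $k=0,2$. A connected rotation hypersurface has at most two ends.
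\end{proof}

For $k=3$ the asymptotic directions of these examples span a plane, and the rotations fixing it form exactly the group $O(2)$ predicted by Theorem~\ref{thm:structure}. Thus the symmetry in that theorem cannot be improved.

\subsection{The remaining cases}
Two questions about hypersurfaces of finite topology in $\R^4$ are not settled here.

The first is whether a bounded end can exist. The proof of Theorem~\ref{thm:three} shows that every end is either bounded, or properly immersed within bounded distance of a ray. Excluding the first alternative would remove the only extrinsic hypothesis from that theorem.

The second is whether every proper end converges to a Delaunay hypersurface, as the ends in Theorem~\ref{thm:examples} do. For mean curvature, the proof in \cite{KKS} relies on area and curvature estimates. Our arguments avoid such estimates and do not supply them.

\end{document}
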